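# The dynamic Kirchhoff rod as a limit of three-dimensional nonlinear elastodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive Kirchhoff's equations of motion for a closed elastic rod from three-dimensional nonlinear elastodynamics, with displacements and rotations of order one and without viscosity or regularization. The rod is assumed to be round or stable under twisting. Every smooth motion of such a rod is, on its whole time interval, the limit of smooth three-dimensional solutions. It is also the limit of all weak solutions that satisfy the energy inequality and whose initial data converge in energy. The proof adapts a corrected energy used by Li, Wang and Zeng for inertial liquid crystals.

## 1. Introduction

### Previous results

Kirchhoff's theory describes a rod of thickness $h\to0$ in the *bending regime*, where strains are $O(h)$ and rotations are of order one.

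Without inertia, its derivation from nonlinear elasticity is well understood. Mora and Müller proved Γ-convergence and convergence of equilibria [MM1, MM2]. Neukamm and Richter treated quasistatic elastoplastic and viscoelastic evolutions, with a strain-gradient regularization [NR1, NR2].

With inertia, the known results concern deformations close to a rigid motion.

- Abels, Mora and Müller proved long-time existence and convergence for plates in the von Kármán and linear regimes [AMM1, AMM2].
- Abels and Ameismeier did so for periodic rods in a regime where the limit is a linear beam equation [AA1, AA2].
- Cianci and Schmidt [CS] reached the von Kármán regime for rods, where displacements are $O(h)$. They assume that weak solutions exist.

Ge, Kruse and Marsden [GKM] studied limits of the Hamiltonian structure, which does not give convergence of solutions. To my knowledge, neither existence on the relevant time scale nor convergence was known in the bending regime with inertia. We prove both for closed rods.

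### Setting

Let $\mathbb T=\mathbb R/\ell\mathbb Z$. Let $S\subset\mathbb R^2$ be a smooth bounded connected domain with area one and centroid $0$, and put $\Omega=\mathbb T\times S$. Points are written $(s,\xi)$ with $\xi=(0,\xi_2,\xi_3)$. A prime denotes $\partial_s$, a bar denotes the mean over $S$, and $\hat ab=a\times b$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $L^2$ product and norm, and
$$\nabla_\xi y=(0\,|\,\partial_2y\,|\,\partial_3y),\qquad \nabla_hy=y'\otimes e_1+h^{-1}\nabla_\xi y .$$

The stored energy $W\in C^1(\mathbb R^{3\times3})$ is smooth near $SO(3)$, vanishes at $I$, and satisfies
$$W(QF)=W(F)\ \ (Q\in SO(3)),\qquad W(F)\ge c\operatorname{dist}^2(F,SO(3)),\qquad |DW(F)|\le C(1+|F|).$$
No isotropy or convexity is assumed. For a smooth force $f(t,s)$, consider
$$y_{tt}=h^{-2}\operatorname{div}_hDW(\nabla_hy)+f\ \text{ in }\Omega,\qquad DW(\nabla_hy)\nu=0\ \text{ on }\partial\Omega. \tag{1}$$
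This is elastodynamics on $\mathbb T\times hS$, with physical time $t/h$. Put $\mathcal I^h(y)=h^{-2}\int_\Omega W(\nabla_hy)$ and $\mathcal E(y)=\frac12\|y_t\|^2+\mathcal I^h(y)$.

A *weak solution* is a map $y\in L^\infty_tH^1\cap W^{1,\infty}_tL^2$ such that, for all $z$ in the same space and a.e. $t$,
$$\langle y_t,z\rangle\Big|_0^t=\int_0^t\langle y_t,z_t\rangle-h^{-2}\langle DW(\nabla_hy),\nabla_hz\rangle+\langle f,z\rangle,\qquad \mathcal E(y)\Big|_0^t\le\int_0^t\langle f,y_t\rangle .$$

Let $\mathbb C=D^2W(I)$ and $G(\kappa,a,u)=(a+\kappa\times\xi)\otimes e_1+\nabla_\xi u$. The stiffness matrix of [MM1] is the symmetric positive definite matrix $B$ given by
$$B\kappa\cdot\kappa=\min\Big\{\int_S\mathbb CG:G\ :\ a\in\mathbb R^3,\ u\in H^1(S;\mathbb R^3)\Big\}. \tag{2}$$
For a frame $R(t,s)\in SO(3)$ put
$$\tau=Re_1,\quad R'=R\hat\kappa,\quad R_t=R\hat\omega,\quad m=RB\kappa,\quad \mathcal I(R)=\tfrac12\int_{\mathbb T}B\kappa\cdot\kappa .$$
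*Kirchhoff's equations* for the centreline $\gamma$, the frame $R$ and the contact force $n$ are
$$\gamma'=\tau,\qquad \gamma_{tt}=n'+f,\qquad m'+\tau\times n=0. \tag{3}$$

Twisting has no inertia in (3), so the frame is a critical point of $\mathcal I$ among the framings of $\gamma(t)$. With $\theta=\phi\tau$, the second variation is
$$q(\phi)=\frac{d^2}{d\epsilon^2}\Big|_{0}\mathcal I(Re^{\epsilon\phi\hat e_1})=\int_{\mathbb T}BR^T\theta'\cdot R^T\theta'+m\cdot(\theta'\times\theta). \tag{4}$$
The frame is *twist-stable* if $q(\phi)>0$ for all nonzero $\phi\in H^1(\mathbb T)$.

Let $O_\alpha=e^{\alpha\hat e_1}$. The rod is *round* if $O_\alpha S=S$ and $W(FO_\alpha)=W(F)$ for all $\alpha$. Then $B=\operatorname{diag}(\beta_1,\beta,\beta)$ and $q(\phi)=\beta_1\int\phi'^2$.

A *regular motion* is a smooth solution of (3) on $[0,T]\times\mathbb T$ for which one of the following holds.

- **(S)** $R(t)$ is twist-stable for every $t$.
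- **(R)** The rod is round and $\int_{\mathbb T}\omega_1$ is constant in time.

The last condition is only a normalization, because for round rods (3) is invariant under $R\mapsto RO_{\alpha(t)}$.

### Results

**Theorem A (existence).** Let $(\gamma,R,n)$ be a regular motion on $[0,T]$. For all small $h$, problem (1) has a smooth solution $y^h$ on $[0,T]$ with
$$\sup_{[0,T]\times\Omega}\big(|y^h-\gamma|+|y^h_t-\gamma_t|+|\nabla_hy^h-R|\big)\le Ch .$$
Moreover, $y^h$ has an asymptotic expansion to all orders in $h$ in $C^2([0,T]\times\overline\Omega)$.

**Theorem B (convergence).** Let $(\gamma,R,n)$ be a regular motion on $[0,T]$. Let $y^h$ be any weak solutions of (1) on $[0,T]$ such that, at $t=0$,
$$(y^h,y^h_t,\nabla_hy^h)\to(\gamma,\gamma_t,R)\ \text{ in }L^2,\qquad \mathcal I^h(y^h)\to\mathcal I(R).$$
Then
$$\operatorname*{ess\,sup}_{[0,T]}\Big(\|y^h-\gamma\|_{H^1}+\|y^h_t-\gamma_t\|+\|\nabla_hy^h-RO_{\alpha_h(t)}\|+|\mathcal I^h(y^h)-\mathcal I(R)|\Big)\to0 .$$
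Here $\alpha_h=0$ in case (S), and $\alpha_h$ is a function of time alone in case (R).

**Theorem C (regular motions exist).** Let $\gamma^0,\gamma^1,R^0$ be smooth on $\mathbb T$ and satisfy the necessary conditions
$$(\gamma^0)'=\tau^0,\qquad(\gamma^1)'\cdot\tau^0=0,\qquad(m^0)'\cdot\tau^0=0 .$$
If the rod is round or $R^0$ is twist-stable, then for some $T>0$ there is a regular motion with $(\gamma,\gamma_t,R)|_{t=0}=(\gamma^0,\gamma^1,R^0)$.

For the elastica without torsional energy, local existence is due to Koiso and to Burchard and Thomas; see [Koi, BT].

For a round rod, Theorem C applies to every smooth closed curve with a uniformly twisted frame. If $B=\operatorname{diag}(\beta_1,\beta_2,\beta_3)$, then
$$q(\phi)=\int\beta_1\phi'^2+(\beta_2-\beta_3)(\kappa_3^2-\kappa_2^2)\phi^2.$$
So for $\beta_2>\beta_3$, every closed planar curve bent about the soft axis is twist-stable.

Theorem A depends only on $W$ near $SO(3)$, since $W$ can be modified elsewhere. It therefore also covers densities that blow up as $\det F\to0$. We do not treat rods with ends, or non-round rods that fail to be twist-stable. We also do not claim that weak solutions exist for all the data allowed in Theorem B.

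### Method

The Hessian of $\mathcal I^h$ has size $h^{-2}$, and its approximate kernel turns with the rod. Its time derivative therefore produces a singular term in the energy estimate.

Li, Wang and Zeng [LWZ], building on [LW], met the same obstruction in the uniaxial limit of the Qian–Sheng model. They write the singular term as the stiff force paired with an expression of order zero in the error. The equation turns this pairing into a time derivative, which is added to the energy. A large multiple of the squared $L^2$ norm then restores positivity.

We carry out this idea for the relative energy of Dafermos [D]. The field that makes it work for rods is the nonlocal corrector (22). Frame indifference makes the cancellation exact at the nonlinear level, which is why weak solutions can be included.

## 2. The one-dimensional equations

Write $v=v_1e_1+v_\perp$, and let $J=\hat e_1$, so that $J^2=-I$ on $e_1^\perp$. The tangent of a closed curve is not constant. Hence
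$$\kappa_\perp\not\equiv0,\qquad \int_{\mathbb T}(I-\tau\otimes\tau)\ \text{ is positive definite}. \tag{5}$$
Put $\mathcal D=\partial_s+\hat\kappa$, $\mathcal D_t=\partial_t+\hat\omega$ and $M(\kappa)=B\kappa'+\kappa\times B\kappa$. The last equation of (3) reads $M(\kappa)+e_1\times R^Tn=0$.

Under a variation $Re^{\epsilon\hat\psi}$, the quantities $\kappa,\omega,M$ vary by $\mathcal D\psi,\ \mathcal D_t\psi,\ -\mathcal H_\kappa\psi$, where
$$-\mathcal H_\kappa\psi=B\psi''+(B\hat\kappa+\hat\kappa B-\widehat{B\kappa})\psi'+\mathsf E(\kappa,\kappa')\psi$$
and $\mathsf E$ is a polynomial. The coefficient of $\psi'$ is skew. Also $q(\phi)=\int\phi\,(\mathcal H(\phi e_1))_1$.

Below, $k\ge3$ and $\kappa\in H^{k+1}$ is $H^4$-close to the strain of a fixed smooth closed framed curve. Unless the rod is round, that frame is twist-stable.

**Eliminating the twist.** For $v\perp e_1$, let $\mathcal Tv$ be the unique $\psi$ with $\psi_\perp=v$ and $(\mathcal H\psi)_1=0$. In the round case $(\mathcal H\psi)_1=-\beta_1(\mathcal D\psi)_1'$, and we impose $\int\psi_1=0$ to get uniqueness.

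Write $\psi=\Pi v+\phi e_1$, where $\Pi v=v-B_{11}^{-1}(Bv)_1e_1$. Since $(B\Pi v)_1=0$, the equation for $\phi$ contains only one derivative of $v$. So $v\mapsto\phi$ maps $H^k$ to $H^{k+1}$. We have $\mathcal H\psi=\Pi^T\mathcal H\psi$ and $\Pi^TBe_1=0$. Therefore
$$-\mathcal H\mathcal Tv=B_*v''+b_1Jv'+\mathcal K_1v. \tag{6}$$
Here $B_*=\Pi^TB\Pi>0$, the scalar $b_1$ is linear in $\kappa$, and $\mathcal K_1$ is bounded on $H^k$.

**Eliminating the tension.** Given $X\perp e_1$ and $g$, there is a unique $N=N_1e_1+JX$ with $(\mathcal D^2N+g)_1=0$. Indeed, this equation expresses $N_1''-|\kappa_\perp|^2N_1$ in terms of $X,X',g$, and (5) makes it uniquely solvable. With $b_2=-2\kappa_1$,
$$e_1\times(\mathcal D^2N+g)=-X''+b_2JX'+\mathcal K_2(X,g), \tag{7}$$
where $\mathcal K_2$ is bounded on $H^k$.

The operators $\mathcal T,\mathcal K_1,\mathcal K_2$ are built from products, derivatives and inverses of scalar elliptic operators with constant leading coefficient. They depend smoothly on $\kappa\in H^{k+1}$. By Moser's inequalities they are tame:
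$$\|\mathcal Kv\|_{H^k}\le C_k(\|v\|_{H^k}+\|\kappa\|_{H^{k+1}}\|v\|_{H^3}).$$

**Lemma 1.** For smooth $b=(b_1,b_2)$, smooth $\Phi=(\Phi_1,\Phi_2)$ and smooth data, the system
$$X_t=B_*V''+b_1JV'+\Phi_1,\qquad V_t=-X''+b_2JX'+\Phi_2 \tag{8}$$
has a smooth solution $U=(X,V)$. It satisfies
$$\|U(t)\|_{H^k}\le C\|U(0)\|_{H^k}+C\int_0^t\Big(\|\Phi\|_{H^k}+(1+\|b_t\|_{L^\infty})\|U\|_{H^k}+\|b\|_{H^{k+1}}\|U\|_{H^3}\Big),$$
where $C$ depends on $k$ and $\sup_t\|b\|_{H^3}$. Solvability persists if $\Phi$ contains a term $\mathcal K(t)U$, with $\mathcal K$ smooth in $t$ and bounded on every $H^k$.

*Proof.* For large $L$, the operators
$$\mathcal A_1=-B_*\partial_s^2-b_1J\partial_s-\tfrac12b_1'J+L,\qquad \mathcal A_2=-\partial_s^2+b_2J\partial_s+\tfrac12b_2'J+L$$
are symmetric and coercive on $H^1$. For $j\le k-1$, the pair $(X_j,V_j)=\partial_s^jU$ solves $\partial_tX_j=-\mathcal A_1V_j$ and $\partial_tV_j=\mathcal A_2X_j$ up to errors. The leading coefficients are constant, so Moser's inequalities bound the errors in $H^1$ by the integrand above.

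Differentiate $\langle\mathcal A_2X_j,X_j\rangle+\langle\mathcal A_1V_j,V_j\rangle$ in time. The two terms $\mp2\langle\mathcal A_2X_j,\mathcal A_1V_j\rangle$ cancel, and the estimate follows. The same computation applies to Fourier–Galerkin approximations. With Gronwall's inequality this gives both existence statements. ∎

**Proof of Theorem C.** We use the unknowns $(R,X,V)\in H^k$, where $R$ is matrix-valued and $X,V\perp e_1$. The last two stand for $M(\kappa)$ and $\omega_\perp$.

Let $\kappa^{(0)}\in H^{k-1}$ be the axial vector of the skew part of $R^TR'$. Define
$$\kappa^{(j+1)}=(1+\partial_s)^{-1}\big(\kappa^{(j)}+B^{-1}(X-\kappa^{(j)}\times B\kappa^{(j)})\big),\qquad \kappa:=\kappa^{(2)}\in H^{k+1}.$$
If $X=M(\kappa^{(0)})$, then $\kappa=\kappa^{(0)}$. Using this $\kappa$, put $\omega=\mathcal TV$ and $g=R^Tf'-\omega\times(V\times e_1)$, and define $N$ as in (7). Consider
$$R_t=R\hat\omega,\qquad X_t=-\mathcal H_\kappa\omega,\qquad V_t=e_1\times(\mathcal D^2N+g). \tag{9}$$
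The data are $R^0$, $M(\kappa^0)$, and the field $V^0$ with $R^0(V^0\times e_1)=(\gamma^1)'$.

By (6) and (7), the last two equations have the form (8). The maps from $(R,X,V)\in H^k$ to $b\in H^{k+1}$ and to $(\Phi,R\hat\omega)\in H^k$ are smooth and tame.

Iterate, computing $b$, $\Phi$ and $R\hat\omega$ from the previous iterate. For short times, Lemma 1 and the equations keep the iterates bounded in $C_tH^4\cap C^1_tH^2$. This bounds $b_t$ and, by interpolation, keeps the iterates $H^3$-close to the data. Lemma 1 applied to differences gives a contraction in $C_tH^3$. For $k>4$ the estimate is linear in the highest norm, so all $H^k$ norms are bounded on the same time interval. The limit is a smooth solution of (9), and $R\in SO(3)$.

Now $\kappa^{(0)}_t=\omega'+\kappa^{(0)}\times\omega$. So $\Delta=X-M(\kappa^{(0)})$ satisfies $\Delta_t=(\mathcal H_{\kappa^{(0)}}-\mathcal H_\kappa)\omega$. Since $\kappa^{(1)}-\kappa^{(0)}=(1+\partial_s)^{-1}B^{-1}\Delta$, we get
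$$\|\Delta_t\|\le C\|\kappa-\kappa^{(0)}\|_{H^1}\le C\|\Delta\|.$$
Thus $\Delta=0$. With $n=RN$ we obtain $m'+\tau\times n=0$ and $\tau_{tt}=n''+f'$.

Define $\gamma$ by $\gamma_{tt}=n'+f$ and the given data. Then $\gamma'=\tau$. Twist-stability persists for a short time, and in the round case $\int\omega_1=0$. ∎

From now on a regular motion on $[0,T]$ is fixed.

**Lemma 2.** For smooth $g_1,g_2$, the linearized system
$$\rho'=R(\psi\times e_1)+g_1,\qquad \rho_{tt}=(RN)',\qquad -\mathcal H\psi+e_1\times(N-\psi\times R^Tn)+\mu e_1=g_2 \tag{10}$$
has a smooth solution on $[0,T]\times\mathbb T$. In case (S), $\mu=0$. In case (R), $\mu=\mu(t)$ is an unknown, and $\int_{\mathbb T}(\mathcal D_t\psi)_1$ can be any prescribed smooth function of $t$.

*Proof.* In case (R), let $\mu$ be the mean of $(g_2)_1$. In both cases, the first component of the last equation says that $\psi=\mathcal Tv+\phi_0e_1$, with $v=\psi_\perp$ and $\phi_0$ known. By (6), its other components say that $N_\perp=JX$, where $X=-\mathcal A_1v$ up to a bounded operator applied to $v$ and a known term.

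The first two equations imply
$$\mathcal D_t^2(v\times e_1)=\mathcal D^2N-R^T\partial_t^2g_1 .$$
Eliminating $N_1$ by (7), this becomes
$$v_{tt}=-\mathcal A_2\mathcal A_1v+\mathcal K(t)(\mathcal A_1v,v_t)+g,$$
with $\mathcal K$ bounded on every $H^k$ and $g$ known. This is equivalent to a system of the type in Lemma 1 for $(-\mathcal A_1v,v_t)$, so it is solvable.

By (5), we can choose the data so that $\int_{\mathbb T}(R(v\times e_1)+g_1)$ and its time derivative vanish at $t=0$. The first equation of (10) then gives periodic data for $\rho$ and $\rho_t$. Define $\rho$ by the second equation. The first then holds for all $t$.

In case (R), the symmetry $R\mapsto RO_{\alpha(t)}$ shows that adding $\alpha(t)e_1$ to $\psi$ preserves (10). It changes $\int(\mathcal D_t\psi)_1$ by $\ell\dot\alpha$, which proves the last claim. ∎

## 3. Approximate solutions

Frame indifference gives, wherever the derivatives exist,
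$$DW(QF)=Q\,DW(F),\qquad DW(F):\hat aF=0,\qquad D^2W(F)(\hat aF)=\hat a\,DW(F). \tag{11}$$
The tensor $\mathbb C$ vanishes on skew matrices and is positive definite on symmetric ones.

Let $\mathcal V\subset H^1(S;\mathbb R^3)$ be the $L^2$-orthogonal complement of the maps $c+b\times\xi$. Adding such a map to $u$ changes $G$ by $\hat b-(b\times e_1)\otimes e_1$. So we may take $u\in\mathcal V$ in (2).

If $\operatorname{sym}G=0$, the $(1,1)$ entry gives $\kappa_\perp=0$. The curl of the entries $(1,2),(1,3)$ gives $\kappa_1=0$. Then $u$ has the form $c+b\times\xi$, so $u=0$ and $a=0$. By Korn's inequality, the form in (2) is therefore coercive in $(\kappa,a,u)\in\mathbb R^3\times\mathbb R^3\times\mathcal V$.

The minimizer is unique, smooth, and linear in $\kappa$. Its stress $\Sigma_0=\mathbb CG$ satisfies
$$\int_S\Sigma_0:\nabla_\xi v=0\ \ (v\in H^1),\qquad \overline{\Sigma_0}=0,\qquad \overline{\xi\times\Sigma_0e_1}=B\kappa. \tag{12}$$
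From now on $\Sigma_0$ is evaluated at $\kappa(t,s)$. In this section, $O(\cdot)$ refers to every norm $C^k([0,T]\times\overline\Omega)$, and $O(h^\infty)$ means $O(h^j)$ for every $j$.

**Proposition 3.** For small $h$ there is a smooth solution $Y$ of (1) with force $f+\mathfrak r$, where $\mathfrak r=O(h^\infty)$. It has an asymptotic expansion in powers of $h$. With $F^*=\nabla_hY$, $P^*=DW(F^*)$ and $p^*=(Y-\overline Y)/h$,
$$\begin{gathered}Y=\gamma+O(h),\qquad p^*=R\xi+O(h),\qquad F^*=R+O(h),\\ P^*=hR\Sigma_0+O(h^2),\qquad \overline{P^*e_1}=h^2n+O(h^3),\qquad\mathcal I^h(Y)=\mathcal I(R)+O(h).\end{gathered} \tag{13}$$

*Proof.* **Step 1: a regular system.** We work with formal power series in $h$ with smooth coefficients. The unknowns are:

- vector fields $r,\mathsf n,a,\psi$ of $(t,s)$, where $\psi$ has no constant term;
- a field $u(t,s,\cdot)\in\mathcal V$;
- in case (R), a scalar $\mu(t)$. In case (S) we set $\mu=0$.

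Put $\mathsf R=Re^{\hat\psi}$, $\mathsf R'=\mathsf R\hat{\mathsf k}$, $p=\mathsf R(\xi+hu)$ and $Y=r+hp$. Let $\partial_\vartheta=\xi_2\partial_3-\xi_3\partial_2$, and define
$$\mathsf G=G(\mathsf k,a,u)+h(u'+\mathsf k\times u)\otimes e_1,\qquad \mathsf P=h^{-1}\mathsf R\,DW(I+h\mathsf G),$$
$$\mathcal B(v)=\int_S\mathsf P:\nabla_\xi v-h\int_S\big[(\mathsf Pe_1)'-h(Y_{tt}-f)+\mu\,\partial_\vartheta p\big]\cdot v .$$
We solve

- (a) $r'=\mathsf R(e_1+ha)$;
- (b) $r_{tt}=\mathsf n'+f$;
- (c) $(\overline{p\times\mathsf Pe_1})'+r'\times\mathsf n+\mu\,\overline{p\times\partial_\vartheta p}=h^2\,\overline{p\times p_{tt}}$;
- (d) $\overline{\mathsf Pe_1}=h\mathsf n$;
- (e) $\mathcal B(\mathsf Rv)=0$ for all $v\in\mathcal V$;
- (f) in case (R) only, $\langle p_t,\partial_\vartheta p\rangle=I_0\int_{\mathbb T}\omega_1$, where $I_0=\int_S|\xi|^2$.

No negative power of $h$ occurs. At order zero, the system is solved by the Kirchhoff motion, the minimizer in (2), and $\mu_0=0$.

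At order $j\ge1$, the coefficients with index $j$ solve the linearization of the order-zero system, with sources determined by lower coefficients. Equations (d) and (e) form the coercive problem (2) with a smooth source. So $(a_j,u_j)$ is the minimizer for the strain $\mathcal D\psi_j$, plus a known smooth term. By (12), equations (a)–(c) then reduce to (10) for $(r_j,\psi_j,R^T\mathsf n_j,I_0\mu_j)$. Equation (f) prescribes $\int(\mathcal D_t\psi_j)_1$. Lemma 2 therefore solves the system to all orders.

**Step 2: the series solves (1).** By (a), $\nabla_hY=\mathsf R(I+h\mathsf G)$, so $DW(\nabla_hY)=h\mathsf P$. By (b) and (d), $\mathcal B(c)=0$ for constant $c$. The second identity in (11) gives
$$(r'+hp')\times\mathsf Pe_1+\sum_{i=2,3}\partial_ip\times\mathsf Pe_i=0 .$$
Together with (c) and (d), this yields $\mathcal B(b\times p)=0$ for constant $b$. Every formal test function can be written, order by order, as $c+b\times p+\mathsf Rv$ with $v\in\mathcal V$. Hence $\mathcal B=0$.

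In case (R), test with $\partial_\vartheta p$ and integrate over $\mathbb T$. The stress terms vanish because $\mathcal I^h$ is invariant under rotations of $\xi$. The inertial term is $h^3\partial_t\langle p_t,\partial_\vartheta p\rangle$, which vanishes by (f). Thus $\mu\|\partial_\vartheta p\|^2=0$, so $\mu=0$. In both cases, $\mathcal B=0$ is now exactly (1).

**Step 3: summation.** Borel's lemma gives a smooth $Y$ with this expansion. It satisfies the equation and the boundary condition up to $O(h^\infty)$.

The map $b\mapsto D^2W(R)(b\otimes\nu)\nu$ is positive definite. By the implicit function theorem, there is $b=O(h^\infty)$ on $\partial\Omega$ with $DW(\nabla_hY+b\otimes\nu)\nu=0$. Extend $b$ to $\Omega$ and add $h\varrho b$ to $Y$, where $\varrho(\xi)$ is smooth with $\varrho=0$ and $\nabla\varrho=\nu$ on $\partial S$. The boundary condition now holds exactly. The estimates (13) follow from the expansion and (d). ∎

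The tensor $K=h^{-1}P^*F^{*T}=R\Sigma_0R^T+O(h)$ is symmetric by (11). Its mean is smaller by a factor $h$:
$$h^{-1}\overline K=n\otimes\tau+Z'+O(h),\qquad Z:=\overline{R\Sigma_0e_1\otimes R\xi}. \tag{14}$$
To see this, write
$$h^{-1}\overline K=h^{-2}\,\overline{P^*e_1\otimes(\overline Y'+hp^{*\prime})}+h^{-2}\sum_{i=2,3}\overline{P^*e_i\otimes\partial_ip^*}.$$
Integrate by parts in $S$ and use the equation for $Y$. The last term becomes $h^{-1}\overline{(P^*e_1)'\otimes p^*}+O(h)$. Now (13) gives (14). We also note that $Z:\hat c=m\cdot c$, by (12).

In case (R), put $Y^\alpha(t,s,\xi)=Y(t,s,O_\alpha\xi)$. It has all the properties above, uniformly in $\alpha$, with frame $RO_\alpha$ and the rotated residual $\mathfrak r^\alpha$. The field $\zeta=\partial_\alpha Y^\alpha$ satisfies
$$\overline\zeta=0,\qquad \zeta=hRO_\alpha(e_1\times\xi)+O(h^2). \tag{15}$$
In case (S) we always take $\alpha=0$. We drop $\alpha$ from the notation when it is fixed.

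## 4. Coercivity of the relative energy

Fix $t$ and $\alpha$. Constants are independent of $t$, $\alpha$ and small $h$. For $y\in H^1(\Omega)$, put $w=y-Y$, $F=\nabla_hy$ and $P=DW(F)$. Define
$$\sigma=\|w\|+h^{-1}\|w-\overline w\|,\qquad D=h^{-1}\|\operatorname{dist}(F,SO(3)F^*)\|,$$
$$\mathcal W=h^{-2}\int_\Omega\big(W(F)-W(F^*)-P^*:\nabla_hw\big).$$
By the equation for $Y$,
$$\mathcal W=\mathcal I^h(y)-\mathcal I^h(Y)+\langle Y_{tt}-f-\mathfrak r,w\rangle. \tag{16}$$

We use the rigidity theorem of Friesecke, James and Müller [FJM1, FJM2]. For a bounded Lipschitz domain $U\subset\mathbb R^3$ and $v\in H^1(U;\mathbb R^3)$, there is $Q\in SO(3)$ with $\|\nabla v-Q\|\le C_U\|\operatorname{dist}(\nabla v,SO(3))\|$. The constant is uniform over uniformly bi-Lipschitz images of $U$.

**Lemma 4.** There are $Q\in H^1(\mathbb T;SO(3))$ and $E\in L^2(\Omega)$ such that
$$F=Q(I+hE)F^*,\qquad \|E\|+\|Q'\|\le CD,\qquad \|Q-I\|+\|\nabla_hw\|\le C(\sigma+hD). \tag{17}$$
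Moreover, there are $b(s)$ and $v(s,\xi)$ with $\|b\|+\|v\|+\|\nabla_\xi v\|\le CD$ and
$$QEF^*=(b+Q'p^*+hv')\otimes e_1+\nabla_\xi v,\qquad h^{-1}(w-\overline w)=(Q-I)p^*+hv. \tag{18}$$

*Proof.* Let $h_1=\ell/\lceil\ell/h\rceil$, $s_i=ih_1$ and $U_i=(s_i-h_1,s_i+h_1)\times S$. On $(-1,1)\times S$, the map $(x,\xi)\mapsto h^{-1}Y(s_i+h_1x,\xi)$ has gradient $R(s_i)+O(h)$. So these maps are uniformly bi-Lipschitz.

Apply rigidity to $y\circ(Y|_{U_i})^{-1}$, after dilation. This gives rotations $Q_i$ with
$$\sum_i\int_{U_i}|F(F^*)^{-1}-Q_i|^2\le Ch^2D^2 .$$
Comparing on overlaps gives $\sum_ih|Q_{i+1}-Q_i|^2\le Ch^2D^2$. Define $Q$ by geodesic interpolation of the $Q_i$, and define $E$ by the identity in (17). Then $\|E\|+\|Q'\|\le CD$.

Set $b=h^{-1}(\overline y'-Q\overline Y')$ and $v=h^{-2}(y-\overline y-hQp^*)$. Then $\overline v=0$, and (18) follows by direct computation. In its first identity, the mean of the first column bounds $b$. The other columns bound $\nabla_\xi v$, and Poincaré's inequality bounds $v$.

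Finally, $\int_S|(Q-I)p^*|^2\ge c|Q-I|^2$, because $Q\tau=QRe_2\times QRe_3$. The second identity in (18) now bounds $Q-I$, and $\nabla_hw=(Q-I)F^*+hQEF^*$. ∎

**Lemma 5.** For small $h$,
$$cD^2-C\sigma^2\le\mathcal W\le C(D^2+\sigma^2). \tag{19}$$
There are also $\delta,C_1>0$ with the following property. If $h,\sigma\le\delta$, and in case (R) also $\langle w,\zeta\rangle=0$, then
$$\mathcal W+C_1\|w\|^2\ge c(D^2+\sigma^2). \tag{20}$$

*Proof.* For every matrix $X$,
$$\big|W((I+X)F^*)-W(F^*)-P^*:XF^*-W((I+X)R)\big|\le Ch|X|^2 .$$
For small $X$, this holds because the expression and its gradient vanish at $X=0$ and its Hessian is $O(h)$. For other $X$ it follows from the growth bound on $DW$. Taking $X=hE$ gives
$$\mathcal W=h^{-2}\int_\Omega W(I+hR^TER)-\int_{\mathbb T}h^{-1}\overline K:(Q-I)-\int_\Omega K:(Q-I)E+O(hD^2). \tag{21}$$
The first term is comparable to $D^2$. The tensor $K$ is symmetric, and $\operatorname{sym}(Q-I)=-\frac12(Q-I)^T(Q-I)$. So (14) bounds the second term by $C\|Q-I\|^2$. The third is bounded by $C\|Q-I\|D$. This proves (19).

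By (19), it suffices to prove (20) without $D^2$ on the right. Suppose this fails. Then there is a sequence, indexed by $j$, with $h\to0$, $0<\sigma\to0$ and
$$\mathcal W+j\|w\|^2<\sigma^2/j.$$
By (19), $D\le C\sigma$ and $\|w\|/\sigma\to0$.

Pass to a subsequence along which $t$ and $O_\alpha$ converge, and along which $E/\sigma$, $b/\sigma$, $v/\sigma$ converge weakly to $E_\infty,b_\infty,v_\infty$. We may also assume that $(Q-I)/\sigma$ converges weakly in $H^1(\mathbb T)$, hence uniformly. Its limit is skew; call it $\hat\theta$. By (18),
$$E_\infty R=(b_\infty+\theta'\times R\xi)\otimes e_1+\nabla_\xi v_\infty,\qquad \frac{w-\overline w}{h\sigma}\to\theta\times R\xi\ \text{ in }L^2 .$$
The second limit has norm one, so $\theta\neq0$.

Next, $w'/\sigma\to\theta\times\tau$ while $w/\sigma\to0$. Hence $\theta=\phi\tau$ for some $\phi\neq0$. In case (R), orthogonality and (15) give $\int\phi=0$. In both cases, therefore, $q(\phi)>0$.

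Divide (21) by $\sigma^2$. In the first term, restrict to the set where $|E|\le\sigma h^{-1/2}$ and use Taylor's formula, as in [FJM1]. The complement of this set has vanishing measure, so the truncation does not change the weak limit. By weak lower semicontinuity and (2), the lower limit of the first term is at least
$$\tfrac12\int_\Omega\mathbb C(R^TE_\infty R):(R^TE_\infty R)\ \ge\ \tfrac12\int_{\mathbb T}BR^T\theta'\cdot R^T\theta'.$$
By (14) and $\hat\theta\tau=0$, the second term converges to
$$-\tfrac12\int_{\mathbb T}(n\otimes\tau+Z'):\hat\theta^2=\tfrac12\int_{\mathbb T}Z:(\hat\theta'\hat\theta+\hat\theta\hat\theta').$$
The third term converges to
$$-\int_\Omega R\Sigma_0:\hat\theta E_\infty R=-\int_{\mathbb T}Z:\hat\theta\hat\theta',$$
since $b_\infty$ and $v_\infty$ drop out by (12). The last two limits add up to $\frac12\int m\cdot(\theta'\times\theta)$. By (4), $\liminf\mathcal W/\sigma^2\ge\frac12q(\phi)>0$. This is a contradiction. ∎

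## 5. The corrected energy

For time-dependent $y$, put
$$d_\alpha(t)=\|w_t\|+\sigma+D,$$
computed relative to $Y^\alpha$. Here $w_t=y_t-\partial_tY^\alpha$ is always the derivative at fixed $\alpha$.

**Proposition 6 (stability, uniformly in $h$).** There are $h_0,\eta_0,C>0$ with the following property. Let $h\le h_0$, and let $y$ be a weak solution with force $f+g$ on $[0,T_1]\subset[0,T]$. Suppose that
$$\eta:=d_0(0)+\|g\|_{L^2_tL^2}+\|\mathfrak r\|_{L^2_tL^2}\le\eta_0 .$$
Then $d_{\alpha(t)}(t)\le C\eta$ for a.e. $t\le T_1$. In case (S), $\alpha=0$. In case (R), $\alpha$ is Lipschitz and $|\alpha|\le C\eta/h$.

*Proof.* In Steps 1–3, $\alpha$ is fixed, $d=d_\alpha$, and we work on a time interval where $\sigma\le\delta$. We decrease $\delta$ when necessary. Differential inequalities are meant in integrated form, starting from $t=0$.

**Step 1: the singular term.** Let $A^*=D^2W(F^*)$ and
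$$H_0=\tfrac12\|w_t\|^2+\mathcal W=\mathcal E(y)-\mathcal E(Y)-\langle Y_t,w_t\rangle-h^{-2}\langle P^*,\nabla_hw\rangle .$$
Use the energy inequality for $y$, the equation for $Y$, and the weak formulation tested with $Y_t$. This gives
$$\dot H_0\le h^{-2}\langle F^*_t,\mathcal R\rangle+\langle g-\mathfrak r,w_t\rangle,\qquad \mathcal R:=P-P^*-A^*\nabla_hw .$$
Let $\Lambda=R_tR^T$, a skew matrix. By (13), $F^*_t=\Lambda F^*+h\Gamma$ with $\Gamma$ bounded. By (11) we have the exact identity
$$\Lambda F^*:\mathcal R=-(P-P^*):\Lambda\nabla_hw .$$

We claim that $|\langle\Gamma,\mathcal R\rangle|\le Chd^2$. By (17) and the growth bound on $DW$,
$$P=QP^*+O(h|E|),\qquad P=QP^*+hQA^*(EF^*)+O(h^2|E|^2).$$
The first expansion gives $\|P-P^*\|\le Chd$, which we use below.

Put $\mathsf S=\operatorname{sym}(Q-I)=O(|Q-I|^2)$. Apply (11) to the skew part of $Q-I$ and use the second expansion. This gives
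$$\mathcal R=-A^*(\mathsf SF^*)+O\big(h|Q-I|^2+h|Q-I||E|+h^2|E|^2\big).$$
Also, by (11) and (13),
$$A^*\Gamma=h^{-1}(P^*_t-\Lambda P^*)=R\,\partial_t\Sigma_0+O(h).$$
Now $\overline{\partial_t\Sigma_0}=0$, and $\mathsf SR$ does not depend on $\xi$. Hence $|\langle A^*\Gamma,\mathsf SF^*\rangle|\le Ch\|Q-I\|^2$, and the claim follows. Thus
$$\dot H_0\le-h^{-2}\langle P-P^*,\Lambda\nabla_hw\rangle+Cd^2+\|g-\mathfrak r\|\,d .$$
A direct estimate of the first term gives only $Cd^2/h$. We cancel it instead.

**Step 2: the corrector.** For $\lambda(t)\in\mathbb R^3$, put $\chi=\tau\times\lambda$ and
$$z=\Lambda w+\chi\times y-\int_0^s\big(\Lambda'\overline w+\chi'\times\overline y\big). \tag{22}$$
This field is periodic exactly when
$$\int_{\mathbb T}(\tau'\times\lambda)\times\overline y=-\int_{\mathbb T}\Lambda'\overline w .$$
For $\overline y=\gamma$, the left side is $-\int(I-\tau\otimes\tau)\lambda$. Since $\|\overline y-\gamma\|\le C(\delta+h)$, (5) shows that there is a unique solution $\lambda$. It satisfies $|\lambda|\le C\|w\|$ and $|\dot\lambda|\le C(\|w\|+\|w_t\|)$.

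No derivative of $y$ occurs in (22). So $z$ is an admissible test function, and
$$\|z\|\le C\|w\|,\qquad\|z_t\|\le Cd .$$
Its gradient is
$$\nabla_hz=\Lambda\nabla_hw+\hat\chi F+\big[\Lambda'(w-\overline w)+\chi'\times(y-\overline y)\big]\otimes e_1 .$$
The bracket has norm at most $Chd$. Its pairing with $h^{-2}(P-P^*)$ is therefore $O(d^2)$.

For the middle term, $P:\hat\chi F=0$ by (11), and $K:\hat\chi=0$ by symmetry. So (14) and (17) give
$$h^{-2}\langle P-P^*,\hat\chi F\rangle=-\int_{\mathbb T}h^{-1}\overline K:\hat\chi(Q-I)-\int_\Omega K:\hat\chi QE=O(d^2).$$
Testing the equations for $y$ and $Y$ with $z$ now yields
$$\frac d{dt}\langle w_t,z\rangle=-h^{-2}\langle P-P^*,\Lambda\nabla_hw\rangle+O\big(d^2+\|g-\mathfrak r\|\,d\big).$$

**Step 3: case (S).** Define
$$H=H_0-\langle w_t,z\rangle+C_2\|w\|^2 .$$
The singular terms cancel, and
$$\dot H\le C\big(d^2+\|g\|^2+\|\mathfrak r\|^2\big). \tag{23}$$
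For large $C_2$, Lemma 5 and $\|z\|\le C\|w\|$ give $cd^2\le H\le Cd^2$. Gronwall's inequality gives $d\le C\eta$ a.e., as long as $\sigma\le\delta$. The function $\sigma$ is continuous in time, and $\sigma\le d$. So for small $\eta_0$ the estimate holds up to $T_1$.

**Step 4: case (R).** We choose $\alpha(t)$ so that
$$\Theta(t,\alpha):=h^{-2}\langle y-Y^\alpha,\zeta\rangle=0.$$
Since $\overline\zeta=0$, only $w-\overline w$ enters pairings with $\zeta$ and its derivatives. By (15), whenever $\sigma\le\delta$,
$$|\Theta|\le C\sigma,\qquad\partial_\alpha\Theta\le-c,\qquad|\partial_t\Theta|\le Cd/h .$$
Moreover $d_\alpha\le d_0+C|\alpha|$. For the term $D$, this holds because $(RO_\alpha)^T\nabla_hY^\alpha$ has $\alpha$-derivative $O(h)$.

So $\Theta(0,\cdot)$ has a zero with $|\alpha(0)|+d_{\alpha(0)}(0)\le C\eta$. By the implicit function theorem, it continues as a Lipschitz function while $\sigma\le\delta$, and $|\dot\alpha|\le Cd/h$.

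Repeat Steps 1–3 with $\alpha=\alpha(t)$. The test functions remain admissible. The only new term in $\dot H$ is $\dot\alpha\,\partial_\alpha H$.

The quantities $\Lambda$, $\tau$, $\overline w$ and $\mathcal I^h(Y^\alpha)$ do not depend on $\alpha$. Using also (16), we get
$$\partial_\alpha w=-\zeta,\qquad\partial_\alpha w_t=-\zeta_t,\qquad\partial_\alpha z=-\Lambda\zeta,\qquad\partial_\alpha\mathcal W=\langle\zeta_{tt}-\partial_\alpha\mathfrak r^\alpha,w\rangle .$$
Thus $|\partial_\alpha H|\le Chd$, and the new term is $O(d^2)$. So (23) still holds. Lemma 5 applies because $\Theta=0$, and we conclude as in Step 3. Integrating the bound for $\dot\alpha$ gives $|\alpha|\le C\eta/h$. ∎

**Proof of Theorem B.** At $t=0$, the hypotheses, (13) and Poincaré's inequality on $S$ give $\sigma\to0$ and $\|w_t\|\to0$. By (16), $\mathcal W\to0$. Then (19) gives $D\to0$. Hence $d_0(0)\to0$.

Proposition 6 with $g=0$ gives $\operatorname{ess\,sup}_td_{\alpha_h(t)}(t)\to0$. The convergence of the norms follows from (13) and (17). The convergence of the energy follows from (16) and (19). ∎

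## 6. Proof of Theorem A

There is $\delta_1>0$ such that, if $|F-R|\le\delta_1$ and $h$ is small, then
$$\langle D^2W(F)\nabla_hv,\nabla_hv\rangle\ge c\|\nabla_hv\|^2-Ch^{-2}\|v\|^2. \tag{24}$$
Indeed, on each cell $U_i$ from Lemma 4 we have $D^2W(F)=D^2W(R(s_i))+O(\delta_1+h)$. Apply Korn's second inequality to $R(s_i)^Tv$ on the rescaled cell, and sum over $i$.

For fixed $h$ we use Koch's local existence theorem for quasilinear Neumann problems [Ko]; see also [AA1, Theorem 3.2] for periodic rods. Its structural hypotheses hold by (24) and the symmetry of $D^2W$. The domain $\Omega$ can be mapped onto a solid torus in $\mathbb R^3$ by a volume-preserving diffeomorphism. The theorem gives the following.

> Suppose that the force and data are smooth, the compatibility conditions hold to all orders, and initially $|\nabla_hy-R|<\delta_1/2$. Then there is a unique local smooth solution. It continues as long as $|\nabla_hy-R|\le\delta_1/2$ and its space-time derivatives of order at most two remain bounded.

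Put $w=y-Y$, now with $\alpha=0$. Let $w_j=\partial_t^jw$ and
$$\mathcal N(t)=\sup_{[0,t]}\sum_{j=0}^4\|w_j\|_{H^{4-j}(\Omega)} .$$

**Lemma 7.** Let $y$ be a local smooth solution with force $f+g$. Suppose that
$$\eta:=\mathcal N(0)+\|g\|_{C^3}+\|\mathfrak r\|_{C^3}=O(h^\infty).$$
Then, for small $h$, $y$ exists on $[0,T]$ and $\mathcal N(T)=O(h^\infty)$.

*Proof.* Write $a\preceq b$ if $a\le Ch^{-p}b$ for some fixed $C$ and $p$. Such losses are harmless provided they do not enter a Gronwall exponent.

Work on an interval where $\mathcal N\le h^3$. There $F-R=O(h)$, and $F_t$ is bounded uniformly in $h$. Put $\epsilon_j=\|w_{j+1}\|+h^{-1}\|\nabla_hw_j\|$. Proposition 6, including its bound on $\alpha$, gives
$$\|w\|+\epsilon_0\preceq\eta .$$

*Time derivatives.* Let $A=D^2W(F)$. For $j=1,2,3$, write $\partial_t^j(P-P^*)=A\nabla_hw_j+\mathcal C_j$. Since $F$ and $F_t$ are bounded, the chain rule gives
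$$|\mathcal C_j|\le C\sum_{i<j}|\nabla_hw_i|,\qquad|\partial_t\mathcal C_j|\le C\sum_{i\le j}|\nabla_hw_i|+C|\nabla_hw_2|^2 .$$
Also $\|\nabla_hw_2\|_{L^4}^2\preceq\mathcal N^2$.

Differentiate the equation $j$ times in $t$ and test with $w_{j+1}$. The boundary terms vanish, and
$$\begin{aligned}\frac d{dt}\Big[\tfrac12\|w_{j+1}\|^2&+h^{-2}\big\langle\tfrac12A\nabla_hw_j+\mathcal C_j,\nabla_hw_j\big\rangle\Big]\\&=h^{-2}\big\langle\tfrac12A_t\nabla_hw_j+\partial_t\mathcal C_j,\nabla_hw_j\big\rangle+\langle\partial_t^j(g-\mathfrak r),w_{j+1}\rangle .\end{aligned}$$
Integrate, and use (24) together with $\|w_j\|\le\epsilon_{j-1}$. This gives
$$\epsilon_j(t)^2\le C\int_0^t\epsilon_j^2+Ch^{-p}\Big(\eta+\mathcal N(t)^2+\sup_{[0,t]}\sum_{i<j}\epsilon_i\Big)^2 .$$
The constant in front of the integral does not depend on $h$. By Gronwall's inequality and induction, $\epsilon_j\preceq\eta+\mathcal N^2$ for $j\le3$.

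*Space derivatives.* Let $k\ge2$ and $j+k\le4$. Write $\partial_t^j(P-P^*)=A^*\nabla_hw_j+\mathcal C_j^*$. Then
$$\operatorname{div}_h(A^*\nabla_hw_j+\mathcal C_j^*)=h^2\big(w_{j+2}-\partial_t^j(g-\mathfrak r)\big),\qquad(A^*\nabla_hw_j+\mathcal C_j^*)\nu=0 .$$
The remainder $P-P^*-A^*\nabla_hw$ is quadratic in $\nabla_hw$. So Sobolev product estimates give
$$\|\mathcal C_j^*\|_{H^{k-1}}\preceq\sum_{i<j}\|w_i\|_{H^k}+\mathcal N^2.$$

In the variables $(s/h,\xi)$, this Neumann problem has uniformly smooth coefficients, and (24) is a uniform Gårding inequality. Apply local elliptic estimates on segments of unit length, sum them, and scale back. This gives
$$\|w_j\|_{H^k}\preceq\|w_{j+2}\|_{H^{k-2}}+\|w_j\|_{H^1}+\sum_{i<j}\|w_i\|_{H^k}+\eta+\mathcal N^2 .$$

Induction on $k$, and on $j$ for fixed $k$, yields $\mathcal N\le Ch^{-p}(\eta+\mathcal N^2)$ for a fixed $p\ge3$. As long as $\mathcal N\le h^{p+1}$, this implies
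$$\mathcal N\le2Ch^{-p}\eta\le\tfrac12h^{p+1}$$
for small $h$. Since $\mathcal N$ controls the $C^2$ norm of $w$, continuity and the continuation criterion complete the proof. ∎

It remains to find compatible initial data. Let $\varphi(t)$ be smooth, with $\varphi=1$ near $0$ and $\varphi=0$ near $T$. Solve (1) with force $f+\varphi\mathfrak r$ and the initial data of $Y$. These data are compatible, because $Y$ itself solves this problem near $t=0$. By Lemma 7, the solution reaches $t=T$ with $\mathcal N(T)=O(h^\infty)$.

Near $t=T$ this solution satisfies (1) with force exactly $f$. Its data at $T$ are therefore compatible for that problem. Solve (1) backwards from these data, with force $f$. All hypotheses are invariant under time reversal, so Lemma 7 applies with $g=0$.

We obtain a smooth solution $y^h$ of (1) on $[0,T]$ with
$$\|y^h-Y\|_{C^2([0,T]\times\overline\Omega)}=O(h^\infty).$$
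Theorem A now follows from Proposition 3. ∎

## References

[AA1] H. Abels, T. Ameismeier, *Large times existence for thin vibrating rods*, Asymptot. Anal. 131 (2023); arXiv:2109.11618.

[AA2] H. Abels, T. Ameismeier, *Convergence of thin vibrating rods to a linear beam equation*, Z. Angew. Math. Phys. 73 (2022), 166.

[AMM1] H. Abels, M. G. Mora, S. Müller, *Large time existence for thin vibrating plates*, arXiv:0909.2796.

[AMM2] H. Abels, M. G. Mora, S. Müller, *The time-dependent von Kármán plate equation as a limit of 3d nonlinear elasticity*, arXiv:0912.4135.

[BT] A. Burchard, L. E. Thomas, *On the Cauchy problem for a dynamical Euler's elastica*, Comm. Partial Differential Equations 28 (2003).

[CS] F. Cianci, B. Schmidt, *Dimension reduction for time-dependent von Kármán rods*, arXiv:2510.20623.

[D] C. M. Dafermos, *The second law of thermodynamics and stability*, Arch. Ration. Mech. Anal. 70 (1979).

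[FJM1] G. Friesecke, R. D. James, S. Müller, *A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity*, Comm. Pure Appl. Math. 55 (2002).

[FJM2] G. Friesecke, R. D. James, S. Müller, *A hierarchy of plate models derived from nonlinear elasticity by Gamma-convergence*, Arch. Ration. Mech. Anal. 180 (2006).

[GKM] Z. Ge, H. P. Kruse, J. E. Marsden, *The limits of Hamiltonian structures in three-dimensional elasticity, shells, and rods*, J. Nonlinear Sci. 6 (1996).

[Ko] H. Koch, *Mixed problems for fully nonlinear hyperbolic equations*, Math. Z. 214 (1993).

[Koi] N. Koiso, *On motion of an elastic wire in a Riemannian manifold and singular perturbation*, Osaka J. Math. 52 (2015), and the earlier work cited there.

[LW] S. Li, W. Wang, *Rigorous justification of the uniaxial limit from the Qian–Sheng inertial Q-tensor theory to the Ericksen–Leslie theory*, SIAM J. Math. Anal. 52 (2020).

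[LWZ] S. Li, W. Wang, Q. Zeng, *Rigorous uniaxial limit of the Qian–Sheng inertial Q-tensor hydrodynamics for liquid crystals*, arXiv preprint, January 2024.

[MM1] M. G. Mora, S. Müller, *Derivation of the nonlinear bending-torsion theory for inextensible rods by Γ-convergence*, Calc. Var. Partial Differential Equations 18 (2003).

[MM2] M. G. Mora, S. Müller, *Convergence of equilibria of three-dimensional thin elastic beams*, Proc. Roy. Soc. Edinburgh Sect. A 138 (2008).

[NR1] S. Neukamm, K. Richter, *Dimension reduction for elastoplastic rods in the bending regime*, arXiv:2409.08646.

[NR2] S. Neukamm, K. Richter, *Derivation of a bending model for rods from finite viscoelasticity*, arXiv:2611.04584.
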